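\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem*{Def*}{Definition}
\newtheorem{Example}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Question}[Thm]{Question}
\newtheorem{Remark}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\aug}{\mathfrak{a}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\cover}[1]{\widetilde{#1}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\Spin}{Spin}
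\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\tors}{tors}

\begin{document}

\title{Growth of Betti Numbers Below the Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $X$ be a compact, irreducible locally symmetric space of noncompact type.
This paper concerns the homology of the finite covers $X'$ of $X$, with
coefficients in $\Z$ or in an arbitrary field $\F$. Counting cells shows that
$b_q(X';\F)$ and $\log\abs{\tors H_q(X';\Z)}$ are at most linear in
$\Vol(X')$.

Over $\Q$, much more is known. L\"uck's Theorem \cite{luck} identifies the
linear term. Clair and Whyte \cite{cw}, following Sarnak and Xue \cite{sx},
showed that a gap in the $L^2$ spectrum gives
$b_q(X';\Q)\le C\Vol(X')e^{-c\Inj(X')}$ for regular covers, and they asked how
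large the Betti numbers of a compact locally symmetric space can really be.
When $q$ is less than the real rank, the vanishing theorems of Matsushima,
Borel--Wallach and Zuckerman \cite{bw} give the answer: $b_q(X';\Q)$ is bounded.

None of these arguments controls $\F_p$ coefficients, and for general spaces the
mod $p$ Betti numbers can grow linearly while the rational ones do not
\cite{aos}. Conjectures of L\"uck \cite{survey} and of Bergeron and Venkatesh
\cite{bv} predict that, below the rank, the mod $p$ Betti numbers and the
logarithm of the torsion are sublinear. Ab\'ert, Bergeron, Fr\c{a}czyk and
Gaboriau \cite{abfg} proved this for noncompact arithmetic spaces, in degrees
below the $\Q$-rank. Their proof rests on unipotent subgroups, which cocompact
lattices do not have. For compact $X$, the published vanishing theorems that we
know of are confined to $q=1$ \cite{agn,fraczyk,fmw,slutsky}. In $p$-adic towers
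the normalized mod $p$ Betti numbers converge \cite{blls}, but that theorem does
not identify the limit.

We prove bounds in higher degrees which are not just sublinear, but polynomial in
the logarithm of the volume. They apply to the following spaces.

\begin{Def*}
Let $V$ be a nondegenerate quadratic space over a number field $k$, with
signature $(r,s)$ at some real place. Let $\cover{X}$ be the symmetric space of
$\Spin(V)(k\otimes\R)$. A manifold $X$ has \emph{orthogonal type $(r,s)$} if it
is the quotient of $\cover{X}$ by a torsion-free group of isometries
commensurable with the image of an arithmetic subgroup of $\Spin(V)(k)$.
\end{Def*}

For instance, the form $\sqrt2(x_1^2+\dots+x_r^2)-y_1^2-\dots-y_s^2$ over
$\Q(\sqrt2)$, with $r\le s$, gives compact manifolds of rank $r$.

\begin{Thm}\label{main}
Let $X$ have orthogonal type $(r,s)$, compact or not. Suppose that
\begin{equation}\label{range}
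  q<r \qquad\text{and}\qquad 7q+3\le s. \tag{$*$}
\end{equation}
Then there is a $C>0$ so that for every connected cover $X'$ of $X$ of finite
degree $d\ge2$, regular or not:
\begin{enumerate}
\item (Betti Numbers) For every field $\F$,
\[ b_q(X';\F)\le C(\log d)^{2q}. \]
\item (Torsion)
\[ \log\abs{\tors H_q(X';\Z)}\le C(\log d)^{2q+1}. \]
\end{enumerate}
\end{Thm}

When $s\ge 7r-4$, condition \eqref{range} allows every $q<r$. With the
arithmeticity theorem, this gives a statement free of arithmetic hypotheses:

\begin{Thm}\label{typeB}
Suppose $r\ge2$, $s\ge7r-4$, and $r+s$ is odd. For every finite volume manifold
$X$ whose universal cover is the symmetric space of $\SO(r,s)$, the bounds of
Theorem~\ref{main} hold in all degrees $q$ below the rank.
\end{Thm}

The logarithm in part (1) only counts the primes dividing the level of the cover.
So in a $p$-adic congruence tower the Betti numbers are \emph{bounded}, uniformly
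over all fields (Theorem~\ref{thm:betti}). This fails in degree $q=r$, already
over $\Q$ (Example~\ref{ex:sharp}).

Behind these bounds is a version of the vanishing theorems of \cite{bw} which
holds for arbitrary coefficients. Put $G=\Spin(V)$, and fix a finite place $\p$
of $k$.

\begin{Def*}
A \emph{tame level} is a subgroup $\Lambda\subset G(k)$ obtained by intersecting
$G(k)$ with a compact open subgroup of the points of $G$ over the finite adeles
away from $\p$. For an abelian group $A$, the \emph{completed cohomology} is
\[
  \Ht^q(\Lambda;A)=\varinjlim_K H^q(\Lambda\cap K;A),
\]
where $K$ runs over the compact open subgroups of $G(k_\p)$.
\end{Def*}

Assume $r\ge1$ and $s\ge3$, so that $\Lambda$ is dense in $G(k_\p)$. The group
$\Lambda$ acts on $\Ht^q(\Lambda;A)$ by conjugation, and $\Lambda\cap K$ fixes
the classes coming from $\Lambda\cap K$. The action therefore extends to
$G(k_\p)$, with open stabilizers.

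\begin{Thm}\label{trivial}
If \eqref{range} holds, then $G(k_\p)$ acts trivially on $\Ht^q(\Lambda;A)$, for
every $\p$, $\Lambda$ and $A$.
\end{Thm}

For $q=1$, Theorem~\ref{trivial} is a consequence of Kneser's solution
\cite{kneser} of the congruence subgroup problem for spin groups, and it can be
viewed as an extension of that result to higher degrees. The closest earlier
result in higher degrees is due to Calegari and Emerton \cite{ce}, who proved
that $\SL_N(\Q_p)$ acts trivially on the completed homology of $\SL_N(\Z)$ when
$N$ is large. Calegari \cite{calegari} used this to study the homology of
congruence subgroups, by the same spectral sequence that we use in
Section~\ref{sec:betti}.

The main step of our proof is Proposition~\ref{key}. It says that the cohomology
of a deep congruence subgroup is annihilated by a product of augmentation ideals
of commuting subgroups of $G(k_\p)$. Polynomial behavior of this general kind is
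familiar for congruence subgroups of $\GL_N$ \cite{putman,cefn,djament}. Letting
an orthogonal group act on a complex of vectors is standard in homological
stability \cite{vogtmann}, and applying strong approximation to stabilizers of
vectors goes back to \cite{kneser}. The new ingredient is the choice of
complexes. They are defined by open conditions only. Conditions at $\p$ make the
commuting subgroups act, and conditions at the real place keep the stabilizers of
large real rank. Weak approximation then makes the complexes highly acyclic.

Theorem~\ref{trivial} is proved in Section~\ref{sec:completed}. The estimates for
congruence covers are Theorems~\ref{thm:betti} and~\ref{thm:torsion}, and
Theorems~\ref{main} and~\ref{typeB} are deduced from them in
Section~\ref{sec:app}.

\section{Blocks}\label{sec:blocks}

This section sets up a class of congruence subgroups which is closed under
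passing to certain stabilizers.

Fix a real place and a finite place $\p$ of $k$. Write $V_\R$ and $V_\p$ for the
two completions of $V$, and $\cO$ for the ring of integers of $k_\p$. The words
positive, negative and signature always refer to $V_\R$, and signature $(r,s)$
means $r$ positive and $s$ negative directions. Put $N=r+s$.

For a nondegenerate subspace $U$, write $G_U=\Spin(U)\subset G$. The groups $G_U$
and $G_{U^\perp}$ commute, and for $U\ne V$ the second is the pointwise
stabilizer of $U$. A tame level for $V$ intersects $G_U(k)$ in a tame level for
$U$. We use two classical facts \cite[Ch.~7]{pr}.
\begin{itemize}
\item (Weak approximation) $V$ is dense in $V_\R\times V_\p$.
\item (Strong approximation) If $U\subset V$ has signature $(r',s')$ with
$r'\ge1$ and $s'\ge3$, and $\Lambda$ is a tame level, then $\Lambda\cap G_U(k)$
is dense in $G_U(k_\p)$.
\end{itemize}

\subsection{Frames}
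A \emph{frame} is an orthogonal basis $e_1,\dots,e_N$ of $V_\p$ with
$d_a=\ip{e_a,e_a}\in\cO$ for all $a$. Let $\cR$ be the $\cO$-subalgebra of the
Clifford algebra of $V_\p$ generated by the $e_a$, with the convention
$e_a^2=d_a$. Put
\[
  K_m=G(k_\p)\cap(1+\p^m\cR).
\]
These compact open subgroups form a neighborhood basis of the identity. For
$I\subset\{1,\dots,N\}$, let $E_I$ be the span of the $e_a$ with $a\in I$.

\begin{Lemma}\label{local}
There is an $m_0$, depending only on $k_\p$ and the numbers $d_a$, so that for
$m\ge m_0$:
\begin{enumerate}
\item Each orbit $K_mE_I$ is open in the Grassmannian of $V_\p$.
\item If $I_1,\dots,I_t$ are disjoint and $W_i\in K_mE_{I_i}$, then
$W_1+\dots+W_t\in K_mE_{I_1\cup\dots\cup I_t}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The Lie algebra of $G(k_\p)$ meets $\cR$ in
$\mathfrak k=\bigoplus_{a<b}\cO e_ae_b$, and $K_m=\exp(\p^m\mathfrak k)$ for
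large $m$. If $Z=\sum_{a<b}z_{ab}e_ae_b$, and we set $z_{ba}=-z_{ab}$, then
\[
  [Z,e_a]=2d_a\sum_{b\ne a}z_{ba}e_b.
\]
Call a matrix $Y=(y_{ba})$, possibly rectangular, \emph{small} if
$y_{ba}\in2d_a\p^m$ for all of its entries. For large $m$, each element of $K_m$
acts on $V_\p$ as $1+Y$ with $Y$ small.

Let $\mathcal U_I$ be the set of graphs of small linear maps $E_I\to E_{I^c}$. It
is open. If $Y$ is small, then $(1+Y)E_I$ is the graph of
$Y_{I^c,I}(1+Y_{I,I})^{-1}$, which is small. So $K_mE_I\subset\mathcal U_I$. The
sum in (2) also has the form $(1+Y)E_I$, with $I=\bigcup I_i$, since smallness is
a condition on each column separately.

It remains to see that $\mathcal U_I\subset K_mE_I$. Let $Z$ range over
combinations of the $e_be_a$ with $b\notin I$ and $a\in I$. In graph coordinates,
$Z\mapsto\exp(Z)E_I$ is analytic near $0$, with invertible derivative
$(z_{ba})\mapsto(2d_az_{ba})$. By the inverse function theorem, for large $m$ it
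maps the set of such $Z$ in $\p^m\mathfrak k$ onto $\mathcal U_I$.
\end{proof}

Enlarge $m_0$ so that the Lemma also holds for each subset of the frame, viewed
as a frame of its span.

\begin{Def}
Suppose $r\ge1$ and $s\ge3$. A \emph{standard group} for $V$ is a group
$\G=\Lambda\cap K$, where $\Lambda$ is a tame level and $K=K_m$ for a chosen
frame and some $m\ge m_0$.

A \emph{block} is a three element subset $B$ of $\{1,\dots,N\}$. Its group is
\[
  P_B=\Spin(E_B)(k_\p)\cap\cR^\times.
\]
\end{Def}

The group $P_B$ is compact and open in $\Spin(E_B)(k_\p)$, and it normalizes $K$.
It acts on $H^*(\G;A)$: an element $c$ acts as conjugation by any
$\g\in\Lambda\cap cK$. Such a $\g$ exists by strong approximation, and is unique
modulo $\G$. The groups of disjoint blocks commute.

Write $\aug(H)$ for the augmentation ideal of $\Z[H]$. Given disjoint blocks
$B_1,\dots,B_t$, put
\[
  J(B_1,\dots,B_t)=\aug(P_{B_1})\cdots\aug(P_{B_t}).
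\]
This is a two-sided ideal in $\Z[P_{B_1}\times\dots\times P_{B_t}]$.

\begin{Example}
The ideal $J(B_1,\dots,B_{2q+1})$ annihilates $V_\p^{\otimes2q}$, because a
tensor product of $2q$ frame vectors misses one of the blocks. It therefore
annihilates the $q^{th}$ exterior power of the Lie algebra $\bigwedge^2V_\p$.
This is the reason for the number $2q+1$ in the next section.
\end{Example}

\subsection{Stabilizers}
Fix a standard group $\G=\Lambda\cap K$. Say that a $k$-subspace $U\subset V$ has
\emph{type $I$} if $U_\p=gE_I$ for some $g\in K$. Such a $U$ is nondegenerate.
Let
\[
  \G_U=\G\cap G_{U^\perp}(k)
\]
be its pointwise stabilizer.

The vectors $ge_a$, $a\notin I$, form a frame for $U^\perp$, with norms among the
$d_a$. Since $g\in\cR^\times$, the group $K_m$ of this frame is
$K\cap G_{U^\perp}(k_\p)$. So $\G_U$ is a standard group for $U^\perp$, provided
that $U^\perp$ has at least one positive and three negative directions. A block
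$B$ disjoint from $I$ is also a block for the new frame, with group $gP_Bg^{-1}$.
We identify this group with $P_B$, and note that
\begin{equation}\label{samecoset}
  gcg^{-1}\in cK \qquad\text{for all } c\in P_B.
\end{equation}

\begin{Lemma}\label{restrict}
Let $U$ have type $I$, let $B$ be a block, and let $c\in P_B$.
\begin{enumerate}
\item Suppose $B\cap I=\emptyset$, and $U^\perp$ has at least one positive and
three negative directions. Then the actions of $c$ on $H^*(\G;A)$ and on
$H^*(\G_U;A)$ are induced by a single element of $\Lambda\cap cK$, which fixes
$U$ pointwise.
\item Suppose $B\subset I$, and $U$ has signature $(1,3)$. Then $(c-1)\xi$
restricts to zero on $\G_U$, for every $\xi\in H^*(\G;A)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In case (1), $gcg^{-1}\in G_{U^\perp}(k_\p)$. Strong approximation gives an
element of $\Lambda\cap G_{U^\perp}(k)$ in $gcg^{-1}K$, and this coset is $cK$ by
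\eqref{samecoset}.

In case (2), $gcg^{-1}\in G_U(k_\p)$, so in the same way $c$ acts as conjugation
by an element of $\Lambda\cap G_U(k)$. This element commutes with $\G_U$.
\end{proof}

\section{The General Estimate}\label{sec:key}

The coefficient group $A$ is fixed in this section, and is left out of the
notation.

\begin{Prop}\label{key}
Suppose the signature $(r,s)$ of $V$ satisfies \eqref{range}. Let $\G$ be a
standard group for $V$, let $B_1,\dots,B_{2q+1}$ be disjoint blocks, and put
$J=J(B_1,\dots,B_{2q+1})$. Then
\[
  J^{3^q}H^q(\G)=0.
\]
\end{Prop}

The proof is by induction on $q$, for all $V$ and $\G$ at once. The case $q=0$ is
clear. For the inductive step we restrict first to the stabilizer of a positive
line, and then to the stabilizer of a negative $3$-space orthogonal to it.
Lemma~\ref{restrict}(2) disposes of the image, and the inductive hypothesis
disposes of the kernel.

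\subsection{Flag complexes}
The following Lemma is known for finite complexes \cite{meshulam,kahle}. Ours are
infinite, so we include the proof.

\begin{Lemma}\label{flag}
Let $\Delta$ be a nonempty flag complex in which every set of at most $2q$
vertices has a common neighbor. Then the reduced integral homology of $\Delta$
vanishes in degrees less than $q$.
\end{Lemma}

\begin{proof}
Use induction on $q$, and cover $\Delta$ by the closed stars of its vertices.
Each star is contractible. Let $2\le t\le q+1$. The intersection of $t$ stars is
the flag complex on the vertices which are equal or adjacent to each of the $t$
centers. It is nonempty, and any $2q-t$ of its vertices have a common neighbor in
it. As $2q-t\ge2(q-t+1)$, its reduced homology vanishes in degrees at most $q-t$.

So in total degree less than $q$, only the bottom row of the Mayer--Vietoris
spectral sequence of the cover is nonzero. This row maps to the chain complex of
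the full simplex on the vertices of $\Delta$, isomorphically in degrees less than
$q$ and surjectively in degree $q$. The Lemma follows.
\end{proof}

\subsection{Restricting to vertex stabilizers}
Let $q\ge1$, and assume Proposition~\ref{key} in degrees less than $q$. Put
\[
  f=3^0+3^1+\dots+3^{q-1},
\]
so that $2f+1=3^q$.

Let $\G=\Lambda\cap K$ be a standard group for some space $V$, not assumed to
satisfy \eqref{range}. Let $B_1,\dots,B_{2q+1}$ be disjoint blocks, with ideal
$J$. Put
\[
  \G^+=\Lambda\cap KP_{B_1}\cdots P_{B_{2q+1}}.
\]
Then $\G$ is normal in $\G^+$, and the groups of the blocks act through
$\G^+/\G$.

Let $I_1,\dots,I_{2q+1}$ be disjoint nonempty sets of indices, each of which is
either one of the $B_j$ or disjoint from all of them. Then $\G^+$ preserves the
set of subspaces of type $I_t$. A \emph{vertex of color $t$} is an ordered basis
of a subspace of type $I_t$.

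\begin{Lemma}\label{descent}
Let $\Delta$ be a nonempty, $\G^+$-invariant flag complex on a set of such
vertices, in which adjacent vertices have different colors. Suppose that:
\begin{enumerate}
\item[(a)] Every set of at most $2q$ vertices has a common neighbor.
\item[(b)] If $U$ is the span of an $i$-simplex, $1\le i\le q$, then the
signature $(r',s')$ of $U^\perp$ satisfies $r'>q-i$ and $s'\ge7(q-i)+3$.
\end{enumerate}
If $\xi\in H^q(\G)$ restricts to zero on the stabilizer of every vertex of
$\Delta$, then $J^f\xi=0$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{local}(2), a simplex $\sigma$ with set of colors $T$ spans a
subspace $U(\sigma)$ of type $\bigcup_{t\in T}I_t$. Since $\G$ preserves colors,
the stabilizer of $\sigma$ is $\G_{U(\sigma)}$. The spectral sequence for
equivariant cohomology is
\[
  E_1^{i,j}=H^j\bigl(\G;C^i(\Delta;A)\bigr)
     =\prod_{\sigma}H^j(\G_{U(\sigma)})
     \ \Longrightarrow\ H^{i+j}_\G(\Delta),
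\]
where $\sigma$ runs over representatives of the $\G$-orbits of $i$-simplices. The
group $\G^+/\G$ acts on the whole spectral sequence.

We claim that $J^{3^{q-i}}$ annihilates $E_1^{i,q-i}$ for $1\le i\le q$. This
term is a finite direct sum of submodules, one for each set $T$ of $i+1$ colors.
Fix $T$. At least
\[
  (2q+1)-(i+1)\ge2(q-i)+1
\]
of the blocks are disjoint from $\bigcup_{t\in T}I_t$. Choose $2(q-i)+1$ of them,
and let $J_T$ be their ideal. By (b) and Lemma~\ref{restrict}(1), the groups of
these blocks preserve the $\G$-orbit of each simplex $\sigma$ with colors $T$,
and act on the factor $H^{q-i}(\G_{U(\sigma)})$ as the groups of blocks of the
standard group $\G_{U(\sigma)}$. By (b) and the inductive hypothesis,
$J_T^{3^{q-i}}$ annihilates every such factor, and hence their product. Since $J$
lies in the ideal generated by $J_T$, and the groups of different blocks commute,
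the claim follows.

By (a) and Lemma~\ref{flag}, the natural map $H^q(\G)\to H^q_\G(\Delta)$ is
injective. Its composition with the edge map to $E_1^{0,q}$ is restriction to the
vertex stabilizers. So the image of $\xi$ lies in a submodule which is filtered
by the $E_\infty^{i,q-i}$ with $1\le i\le q$. By the claim, $J^f$ annihilates
this submodule.
\end{proof}

\subsection{Choosing the complexes}
We keep the notation and the inductive assumption of the last subsection.

\begin{Lemma}\label{positive}
Suppose $r>q$ and $s\ge7q+3$. Let $\xi\in H^q(\G)$ restrict to zero on $\G_L$ for
every positive line $L$ whose type is a single index outside the blocks. Then
$J^f\xi=0$.
\end{Lemma}

\begin{proof}
We have $N\ge8q+4$, so there are $2q+1$ indices outside the blocks. Take these
singletons for the $I_t$. The vertices of $\Delta$ are the positive vectors which
span a line of type $I_t$ for some $t$. Two vertices $v,w$ are adjacent if their
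colors differ and, at the real place,
\[
  \ip{v,w}^2>\ip{v,v}\ip{w,w}.
\]

To check (a), let at most $2q$ vertices be given. Some color $t$ does not occur
among them. As $V_\R$ is indefinite of dimension at least $3$, it has an
isotropic vector $x$ which is orthogonal to none of them. The positive vectors
sufficiently near $x$ satisfy the inequality above with each of the given
vertices, and they form a nonempty open subset of $V_\R$. By
Lemma~\ref{local}(1), the vectors spanning a line in $KE_{I_t}$ form a nonempty
open subset of $V_\p$. Weak approximation gives a vector of $V$ in both sets.
This is a common neighbor, and the same argument shows $\Delta\ne\emptyset$.

For (b), the span of an $i$-simplex with $i\ge1$ has dimension $i+1$, and
contains a plane of signature $(1,1)$. So it has at most $i$ positive and at most
$i$ negative directions. Hence $r'\ge r-i>q-i$ and $s'\ge s-i\ge7(q-i)+3$. Now
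apply Lemma~\ref{descent}.
\end{proof}

The next Lemma asks for one positive direction fewer.

\begin{Lemma}\label{negative}
Suppose $r\ge q$ and $s\ge7q+3$. Let $\xi\in H^q(\G)$ restrict to zero on $\G_W$
for every negative definite subspace $W$ whose type is one of the blocks. Then
$J^f\xi=0$.
\end{Lemma}

\begin{proof}
Take $I_t=B_t$. The vertices of $\Delta$ are the ordered bases of the negative
definite subspaces of type $B_t$, for all $t$. For a negative vector write
$\abs{x}^2=-\ip{x,x}$. Two vertices spanning $W$ and $W'$ are adjacent if their
colors differ and
\[
  \abs{\ip{x,y}}<\frac{\abs{x}\,\abs{y}}{2q+1}
  \qquad\text{for all nonzero } x\in W_\R,\ y\in W'_\R.
\]
This is an open condition at the real place.

At most $2q$ vertices span a subspace of dimension at most $6q$. Since
$s\ge6q+3$, some negative definite $3$-space in $V_\R$ is orthogonal to all of
them. Some color does not occur among them, and weak approximation, applied to
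three vectors, gives a common neighbor of that color. This proves (a), and shows
that $\Delta\ne\emptyset$.

Let $W_0,\dots,W_i$ be spanned by the vertices of a simplex, so that $i\le2q$.
For $x_j\in(W_j)_\R$,
\[
  -\Bigl\langle\sum x_j,\sum x_j\Bigr\rangle
  \ \ge\ \sum\abs{x_j}^2-\frac1{2q+1}\sum_{j\ne l}\abs{x_j}\abs{x_l}
  \ \ge\ \frac1{2q+1}\sum\abs{x_j}^2.
\]
Thus the span of the simplex is negative definite. For $1\le i\le q$ we get
$r'=r>q-i$ and
\[
  s'=s-3(i+1)\ge7q-3i\ge7(q-i)+3.
\]
This is (b), and Lemma~\ref{descent} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Let $q\ge1$ and $\xi\in JH^q(\G)$. Let $L$ be a positive line of type $\{a\}$,
where $a$ is outside the blocks. Then $\G_L$ is a standard group for $L^\perp$,
which has signature $(r-1,s)$, and all $2q+1$ blocks are blocks for $\G_L$.

Let $W\subset L^\perp$ be negative definite, of type $B_t$ with respect to
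$\G_L$. Then $U=L+W$ has signature $(1,3)$. It has type $\{a\}\cup B_t$ with
respect to $\G$. Indeed, $L_\p=gE_{\{a\}}$ and $W_\p=g'gE_{B_t}$, where
$g,g'\in K$ and $g'$ fixes $L_\p$. By Lemma~\ref{restrict}(2), $\xi$ restricts to
zero on $\G_U=(\G_L)_W$.

Lemma~\ref{negative}, applied to $\G_L$, now shows that $J^f$ annihilates the
restriction of $\xi$ to $\G_L$. This restriction map is equivariant by
Lemma~\ref{restrict}(1). So every element of $J^f\xi$ restricts to zero on every
such $\G_L$, and Lemma~\ref{positive} gives $J^{2f}\xi=0$. As $2f+1=3^q$, the
induction is complete.
\end{proof}

\section{Completed Cohomology}\label{sec:completed}

The exponent in Proposition~\ref{key} is independent of the frame and of $m$. We
use this to pass from the compact groups $P_B$ to noncompact ones.

When $N\ge5$, the group $G$ is almost simple, simply connected and isotropic over
$k_\p$. It follows that $G(k_\p)$ is perfect \cite[\S7.2]{pr}, and a theorem of
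Tits \cite{prasad} says that each of its proper open subgroups is compact.

\begin{Lemma}\label{smooth}
Suppose $N\ge5$. Let $M$ be a $\Z[G(k_\p)]$-module in which every element has
open stabilizer. If $H_1,\dots,H_t$ are closed noncompact subgroups of $G(k_\p)$
and
\[
  \aug(H_1)\cdots\aug(H_t)M=0,
\]
then $G(k_\p)$ acts trivially on $M$.
\end{Lemma}

\begin{proof}
Use induction on $t$, where $t=0$ means $M=0$. Let $M_0$ be the submodule of
invariants. The stabilizer of an element of $\aug(H_2)\cdots\aug(H_t)M$ is open
and contains $H_1$, so it is all of $G(k_\p)$. Hence $\aug(H_2)\cdots\aug(H_t)$
annihilates $M/M_0$, and by induction the action on $M/M_0$ is trivial. Then
$g\mapsto g-1$ is a homomorphism from the perfect group $G(k_\p)$ to the abelian
group $\operatorname{Hom}(M/M_0,M_0)$, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{trivial}]
We may assume $q\ge1$, so that $N\ge8q+4\ge6q+5$. A quadratic space of dimension
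at least $5$ over $k_\p$ is isotropic. We can therefore split off $2q+1$ mutually
orthogonal, nondegenerate, isotropic subspaces of dimension $3$ from $V_\p$.
Choose a frame in which they are $E_{B_1},\dots,E_{B_{2q+1}}$. Each group
$\Spin(E_{B_t})(k_\p)$ is isomorphic to $\SL_2(k_\p)$. Let $H_t$ be its subgroup
of upper triangular unipotent matrices.

Choose a finite subset of each $H_t$. Since $P_{B_t}$ is open in $\SL_2(k_\p)$,
this subset lies in $a_tP_{B_t}a_t^{-1}$ for some diagonal matrix $a_t$. Applying
$a_1\cdots a_{2q+1}$ to the frame gives a new frame, whose blocks have groups
$a_tP_{B_t}a_t^{-1}$. Apply Proposition~\ref{key} to the new frame, and let
$m\to\infty$. The finite subsets were arbitrary, so
\[
  \bigl(\aug(H_1)\cdots\aug(H_{2q+1})\bigr)^{3^q}\,\Ht^q(\Lambda;A)=0.
\]
Lemma~\ref{smooth} finishes the proof.
\end{proof}

\section{Betti Numbers}\label{sec:betti}

From now on $V$ and $q$ satisfy \eqref{range}. Note that \eqref{range} then holds
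in all smaller degrees as well. Embed the restriction of scalars $\mathbf G$ of
$G$ from $k$ to $\Q$ in some $\GL_D$. Put $\G(1)=\mathbf G(\Z)$, and let $\G(n)$
be the kernel of reduction mod $n$. The letter $C$ denotes constants which depend
only on $\G(1)\subset\GL_D(\Z)$ and $q$. Let $\omega(n)$ be the number of primes
dividing $n$.

Put $K^{(n)}=\prod_{p\mid n}\mathbf G(\Z_p)$ and
\[
  \Ht_n^j(A)=\varinjlim_m H^j(\G(n^m);A).
\]
For each place $\p$ dividing $n$, this is a direct limit of groups
$\Ht^j(\Lambda;A)$, over tame levels at $\p$. By Theorem~\ref{trivial}, $K^{(n)}$
acts trivially on $\Ht^j_n(A)$ for $j\le q$.

Suppose $\G(n)\subset\G'\subset\G(1)$, and let $K'$ be the closure of $\G'$ in
$K^{(n)}$. The direct limit of the Hochschild--Serre spectral sequences of the
subgroups $\G(n^m)\triangleleft\G'$ is
\begin{equation}\label{HS}
  E_2^{i,j}=H^i\bigl(K';\Ht^j_n(A)\bigr)\ \Longrightarrow\ H^{i+j}(\G';A).
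\end{equation}
Here, and below, the cohomology of a profinite group is continuous cohomology.

\begin{Lemma}\label{profinite}
There is a constant $C(D,i)$ so that for every $n$, every closed subgroup $P$ of
$\prod_{p\mid n}\GL_D(\Z_p)$, and every prime $\ell$,
\[
  \dim H^i(P;\F_\ell)\le C(D,i)\,(1+\omega(n))^i.
\]
\end{Lemma}

\begin{proof}
Restriction to a Sylow subgroup is injective, so assume $P$ is pro-$\ell$. In
this proof, ``bounded'' means bounded in terms of $D$.

For $p\ne\ell$, the image of $P$ in $\GL_D(\Z_p)$ embeds in $\GL_D(\F_p)$. As a
finite $\ell$-group it is monomial over $\overline{\F}_p$, so it has an abelian
normal subgroup with at most $D$ generators and index at most $D!$. It therefore
has a subnormal series of bounded length with cyclic factors.

Let $P_0$ be the kernel of the projection of $P$ to the factors with $p\ne\ell$.
The intersection of $P_0$ with $1+\ell^2M_D(\Z_\ell)$ has index at most
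$\ell^{2D^2}$ in $P_0$, and is torsion-free of rank at most $D^2$. This
intersection has a characteristic uniform subgroup $P_1$, whose index is a
bounded power of $\ell$ \cite[Theorems 3.10 and 4.5]{ddms}. By Lazard's theorem
\cite{lazard}, $H^*(P_1;\F_\ell)$ is an exterior algebra on at most $D^2$
generators.

So $P$ is obtained from $P_1$ by a sequence of extensions with finite cyclic
quotients, whose length is at most a bounded multiple of $1+\omega(n)$. For a
finite cyclic group $Z$ and an $\F_\ell[Z]$-module $M$, we have
$\dim H^i(Z;M)\le\dim M$. Each extension therefore multiplies the Poincar\'e
series by at most $(1-t)^{-1}$, coefficient by coefficient. This gives the bound.
\end{proof}

\begin{Thm}\label{thm:betti}
For every $n$, every group $\G'$ with $\G(n)\subset\G'\subset\G(1)$, and every
field $\F$,
\[
  b_q(\G';\F)\le C\,(1+\omega(n))^{2q}.
\]
\end{Thm}

\begin{proof}
By universal coefficients it is enough to treat $\F=\F_\ell$. Put $w=1+\omega(n)$
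and $h_j=\dim\Ht^j_n(\F_\ell)$. For $j\le q$ the coefficients in \eqref{HS} are
trivial. So $\dim E_2^{0,j}=h_j$, and $\dim E_2^{i,j}\le Cw^ih_j$ for
$i\le q+1$ by Lemma~\ref{profinite}.

First apply \eqref{HS} to $\G(1)$. Its integral homology is finitely generated in
each degree, so $b_j(\G(1);\F_\ell)\le C$ for all $\ell$. The differentials
leaving the position $(0,j)$ land in the positions $(j-i+1,i)$ with $i<j$. Hence
\[
  h_j\le C+C\sum_{i<j}w^{j-i+1}h_i,
\]
and by induction $h_j\le Cw^{2j}$ for $j\le q$. Now apply \eqref{HS} to $\G'$:
\[
  b_q(\G';\F_\ell)\le C\sum_{j\le q}w^{q-j}h_j\le Cw^{2q}. \qedhere
\]
\end{proof}

\section{Torsion}\label{sec:torsion}

Theorem~\ref{thm:betti} bounds the number of generators of the torsion subgroup.
It remains to bound its exponent.

Let $\mathfrak g$ be the intersection of the Lie algebra of $\mathbf G$ with
$M_D(\Z)$. For $m\ge2$, the kernel $K(\ell^m)$ of reduction mod $\ell^m$ on
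$\mathbf G(\Z_\ell)$ is $\exp(\ell^m\mathfrak g\otimes\Z_\ell)$. It is a
saturated, equi-$\ell$-valued group in Lazard's sense. For such groups, Lazard's
comparison of group and Lie algebra cohomology holds integrally, by a theorem of
Huber, Kings and Naumann \cite[\S3]{hkn}:
\[
  H^*(K(\ell^m);\Z_\ell)\cong H^*(\ell^m\mathfrak g\otimes\Z_\ell;\Z_\ell).
\]

\begin{Lemma}\label{lazard}
There is an integer $c\ge1$, depending only on $\mathfrak g$, with the following
property. For every prime $\ell$, $m\ge2$, $g\in\mathbf G(\Z_\ell)$, and discrete
$\ell$-primary torsion group $M$ with trivial action, $(c\ell^m(g-1))^2$
annihilates $H^*(K(\ell^m);M)$.
\end{Lemma}

\begin{proof}
Let $c$ annihilate the torsion in $H^*(\mathfrak g;\Z)$. The
Chevalley--Eilenberg complex of $\ell^m\mathfrak g$ is that of $\mathfrak g$ with
the differential multiplied by $\ell^m$. So $c\ell^m$ annihilates the torsion in
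$H^*(K(\ell^m);\Z_\ell)$.

Over $\Q_\ell$, Lazard's isomorphism is natural, and the connected group
$\mathbf G$ acts trivially on the cohomology of its Lie algebra. So $g-1$ maps
$H^*(K(\ell^m);\Z_\ell)$ into its torsion subgroup, and $c\ell^m(g-1)$
annihilates it. The Lemma now follows from the natural exact sequence
\[
  0\to H^i(K(\ell^m);\Z_\ell)\otimes M\to H^i(K(\ell^m);M)\to
  \operatorname{Tor}\bigl(H^{i+1}(K(\ell^m);\Z_\ell),M\bigr)\to0. \qedhere
\]
\end{proof}

\begin{Thm}\label{thm:torsion}
For $n\ge2$ and $\G(n)\subset\G'\subset\G(1)$, the group $\tors H_q(\G';\Z)$ has
exponent at most $n^C$. Consequently,
\[
  \log\abs{\tors H_q(\G';\Z)}\le C\,(1+\omega(n))^{2q}\log n.
\]
\end{Thm}

\begin{proof}
Replacing $n$ by $n^2$, assume that $n$ is a square. Put $Q=\G(1)/\G(n)$, so that
$\abs{Q}\le n^{D^2}$, and let $g\in\G(1)$.

Apply \eqref{HS} to $\G(n)$, with $A=\Q_\ell/\Z_\ell$. The spectral sequence is
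equivariant for $\G(1)$, and $K'$ is a product of pro-$p$ groups $K(p^m)$, one
for each $p$ dividing $n$. The factors with $p\ne\ell$ do not contribute. For
$j\le q$ the action on the coefficients is trivial, so Lemma~\ref{lazard} shows
that $(cn(g-1))^2$ annihilates $E_2^{i,j}$. This holds for every $\ell$.
Therefore $(cn(g-1))^{2q+2}$ annihilates $H^q(\G(n);\Q/\Z)$ for all $g$, and by
duality it annihilates $H_q(\G(n);\Z)$.

In $\Z[Q]$, the element $\abs{Q}(g-1)$ is $(g-1)^2$ times a polynomial in $g$,
because $g^{\abs{Q}}=1$. So with
\[
  e=(cn)^{2q+2}\abs{Q}^{2q+1},
\]
every $e(g-1)$ annihilates $H_q(\G(n);\Z)$.

Let $c_0$ annihilate $\tors H_q(\G(1);\Z)$, and let $x\in\tors H_q(\G(n);\Z)$.
Pushing $x$ forward to $\G(1)$ and transferring back gives
$c_0\sum_{g\in Q}gx=0$. Multiplying by $e$, we get $c_0e\abs{Q}x=0$.

Finally, transfer from $\G'$ to $\G(n)$, followed by inclusion, is multiplication
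by a divisor of $\abs{Q}$. So $c_0e\abs{Q}^2\le n^C$ annihilates
$\tors H_q(\G';\Z)$. This finite group is generated by
$\max_\ell b_q(\G';\F_\ell)$ elements, and Theorem~\ref{thm:betti} gives the
bound on its order.
\end{proof}

\section{Applications And Questions}\label{sec:app}

To pass from congruence covers to all covers, we quote two results. Both apply
when $r\ge2$ and $s\ge10$, as is the case if \eqref{range} holds with $q\ge1$.

First, every finite index subgroup of $\G(1)$ contains some $\G(n)$. The
congruence kernel is central by Kneser's theorem \cite{kneser}. It is then trivial
by the computation of the metaplectic kernel \cite{metaplectic}, since the real
group $\Spin(r,s)$ is not topologically simply connected.

Second, the level of a congruence subgroup is bounded by a polynomial in its
index (\cite{lubotzky}, \cite[\S6.1]{ls}). Together these say that each finite
index subgroup $\G'\subset\G(1)$ contains $\G(n)$ for some $n$ with
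\begin{equation}\label{level}
  2\le n\le C[\G(1):\G']^C.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume $q\ge1$, and we let constants depend on $X$. Choose a finite index
normal subgroup $\pi_0$ of $\pi_1(X)$ which is isomorphic to a finite index
subgroup of $\G(1)$. Put $\pi'=\pi_1(X')$ and $\G'=\pi'\cap\pi_0$. The index of
$\G'$ in $\G(1)$ is at most $Cd$. By \eqref{level}, $\G'$ contains some $\G(n)$
for which $\log n$ and $1+\omega(n)$ are at most $C\log d$.

The order of $\pi'/\G'$ is bounded independently of $X'$. The Hochschild--Serre
spectral sequence and Theorem~\ref{thm:betti} therefore give
\[
  b_q(X';\F)\le C\sum_{j\le q}b_j(\G';\F)\le C(\log d)^{2q}.
\]
By transfer and Theorem~\ref{thm:torsion}, $\tors H_q(X';\Z)$ has exponent at
most $d^C$. It has at most $C(\log d)^{2q}$ generators by the estimate just
proved, and (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{typeB}]
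By Margulis's theorem, $\pi_1(X)$ is arithmetic. As $r+s$ is odd, the algebraic
group defining it has type $B$, and every simply connected group of type $B$ over
a number field is the spin group of a quadratic form (see \cite{morris}). So $X$
has orthogonal type $(r,s)$. For $q\le r-1$ we have $7q+3\le7r-4\le s$, and
Theorem~\ref{main} applies.
\end{proof}

In particular, the sublinear growth predicted in \cite{survey,bv} holds in these
degrees, with no condition on the sequence of covers:

\begin{Cor}
Let $X$ and $q$ be as in Theorem~\ref{main}. For every field $\F$, and every
sequence of connected finite covers $X_i$ with $\Vol(X_i)\to\infty$,
\[
  \lim_{i\to\infty}\frac{b_q(X_i;\F)}{\Vol(X_i)}
  =\lim_{i\to\infty}\frac{\log\abs{\tors H_q(X_i;\Z)}}{\Vol(X_i)}=0.
\]
\end{Cor}

The next two examples show the limits of possible improvement.

\begin{Example}
The bound in Theorem~\ref{main}(1) cannot be replaced by a constant. Let $n$ be
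the product of the first $t$ primes larger than a suitable constant. By strong
approximation $\G(1)$ maps onto $\prod_{p\mid n}\mathbf G(\F_p)$, which contains
$(\Z/2)^t$. The preimage $\G'$ of this subgroup has $b_1(\G';\F_2)\ge t$, and its
index $d$ satisfies $\log d\le Ct\log t$. So $b_1(\G';\F_2)$ is at least a
constant times $\log d/\log\log d$.
\end{Example}

\begin{Example}\label{ex:sharp}
The condition $q<r$ is sharp in Theorems~\ref{trivial} and~\ref{thm:betti}. Take
the form over $\Q(\sqrt2)$ from the Introduction, with $s$ large. Totally
geodesic submanifolds give classes in $H^r(X';\Q)$, for suitable congruence
covers $X'$, which are not represented by invariant forms \cite{mr}.

Such a class is not fixed by $G(k_\p)$. If it were, its harmonic representative
would be invariant under $\Lambda$, which is dense in $\Spin(r,s)$. A finite
dimensional representation of $G(k_\p)$ with open stabilizers has open kernel,
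and so is trivial. Thus $\Ht^r(\Lambda;\Q)$ is infinite dimensional, and $b_r$ is
unbounded in the $\p$-adic tower.
\end{Example}

The other half of \eqref{range} comes from the room needed for the blocks, and we
have no reason to think it is necessary. When $r=s$, our argument reaches only
about one seventh of the rank.

\begin{Question}
Does Theorem~\ref{main} hold for all $q<\min(r,s)$? Does it hold, below the real
rank, for the congruence covers of every irreducible arithmetic manifold?
\end{Question}

Our proof needs many commuting semisimple subgroups defined over $k$. These are
present in other groups defined by forms, such as unitary groups over fields. They
are absent from the unit group of a division algebra of prime degree, so that case
would need a different idea.

Finally, for hyperbolic manifolds the rank is one, and our theorems say nothing.
There the estimate of Clair and Whyte suggests what to hope for:

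\begin{Question}
Let $X$ be a compact hyperbolic $n$-manifold, and let $q<\frac{n-1}{2}$. Are there
$C,c>0$ so that
\[
  b_q(X';\F_p)\le C\,\frac{\Vol(X')}{e^{c\Inj(X')}}
\]
for all finite regular covers $X'$ of $X$?
\end{Question}

\end{document}
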